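\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage[margin=30truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\newcommand{\BL}{\operatorname{BL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\GG}{\mathfrak{G}_{\mathbb{C}}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\one}{\mathbf{1}}
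\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\title[Gaussian-stability for Brascamp--Lieb inequalities]
{A short proof of Gaussian-stability\\ for Brascamp--Lieb inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the sharpened Brascamp--Lieb inequality of Bennett and Christ, for complex-valued inputs and exponents in $(1,2)$. A stopping time replaces the additive combinatorics on which the original proof rests, and the constants obtained are independent of the dimensions.
\end{abstract}
\maketitle

\section{Introduction}

A Brascamp--Lieb datum $(\bB,\bp)$ consists of linear surjections $B_j:\R^d\to\R^{d_j}$ and exponents $p_j\in[1,\infty]$, for $1\le j\le m$. Its Brascamp--Lieb constant $\BL(\bB,\bp)\in(0,\infty]$ is the least constant for which
\begin{equation}\label{eq:BL}
\int_{\R^d}\prod_{j=1}^m |f_j(B_jx)|\dd x\le \BL(\bB,\bp)\prod_{j=1}^m\|f_j\|_{p_j}
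\end{equation}
for all $f_j\in L^{p_j}(\R^{d_j})$. We need two facts about it. By Lieb's theorem \cite{L}, the least constant is unchanged if the $f_j$ are restricted to positive centered Gaussians. By \cite{BCCT}, if the constant is finite then
\begin{equation}\label{eq:dim}
\dim V\le\sum_{j=1}^m p_j^{-1}\dim(B_jV)\quad\text{for every subspace $V\subset\R^d$.}
\end{equation}

This note concerns inputs for which \eqref{eq:BL} is nearly an equality. Let $\GG(n)$ be the set of \textit{complex Gaussians} $ce^{-Q(x)+b\cdot x}$ on $\R^n$, where $Q$ is a real positive definite quadratic form, $b\in\CC^n$ and $c\in\CC\setminus\{0\}$.

\begin{notation}
Functions are complex-valued, and $p'$ is the exponent conjugate to $p$. We write
\[
\dist_p(f,\GG(n))=\inf_{g\in\GG(n)}\|f-g\|_p,
\qquad
\BL(\bB,\bp;\bff)=\frac{\big|\int_{\R^d}\prod_j f_j\circ B_j\big|}{\prod_j\|f_j\|_{p_j}}.
\]
\end{notation}

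Bennett and Christ \cite[Theorem 1.2]{BC} proved the following theorem, with constants $c(p_j,d_j)$ in place of $c(p_j)$.

\begin{theorem}[Sharpened Brascamp--Lieb inequality]\label{thm:BL}
For each $p\in(1,2)$ there is a constant $c(p)>0$ with the following property. If $\BL(\bB,\bp)<\infty$ and every $p_j$ lies in $(1,2)$, then
\[
\BL(\bB,\bp;\bff)\le\BL(\bB,\bp)\prod_{j=1}^m
\Big[1-c(p_j)\Big(\frac{\dist_{p_j}(f_j,\GG(d_j))}{\|f_j\|_{p_j}}\Big)^2\Big]
\]
for every tuple $\bff=(f_j)$ of nonzero functions $f_j\in L^{p_j}(\R^{d_j})$.
\end{theorem}

Each bracket lies in $[0,1]$, and so Gaussian-stability follows.

\begin{corollary}
Under the same hypotheses, if $\BL(\bB,\bp;\bff)\ge(1-\eps)\BL(\bB,\bp)$ then $\dist_{p_j}(f_j,\GG(d_j))\le(\eps/c(p_j))^{1/2}\|f_j\|_{p_j}$ for each $j$.
\end{corollary}

The proof in \cite{BC} is a brief reduction to the Fourier transform $\widehat f(\xi)=\int f(x)e^{-2\pi ix\cdot\xi}\dd x$. Beckner's inequality \cite{B} states that for $1<p<2$ and $f\in L^p(\R^n)$,
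\begin{equation}\label{eq:HY}
\|\widehat f\|_{p'}\le\bA_p^n\|f\|_p,\qquad \bA_p=\big(p^{1/p}/{p'}^{1/p'}\big)^{1/2},
\end{equation}
and equality holds if $f\in\GG(n)$. The difficulty of Theorem \ref{thm:BL} lies in the stable form of \eqref{eq:HY}, which \cite{BC} quotes from Christ \cite{C}. Christ's proof takes more than fifty pages. It establishes precompactness of extremizing sequences by means of the Balog--Szemer\'edi and Fre\u{\i}man theorems, invokes Lieb's classification of extremizers, and then develops a second variation for a functional that is not twice differentiable. We keep the reduction, and prove Christ's theorem without any of these three steps. The dependence of his constant on the dimension disappears as a by-product.

\begin{theorem}[Dimension-free stable Hausdorff--Young inequality]\label{thm:HY}
For each $p\in(1,2)$ there is a constant $c(p)>0$ such that
\[
\|\widehat f\|_{p'}\le\bA_p^n\Big[1-c(p)\Big(\frac{\dist_p(f,\GG(n))}{\|f\|_p}\Big)^2\Big]\|f\|_p
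\]
for all $n\ge1$ and all nonzero $f\in L^p(\R^n)$.
\end{theorem}

The proof has two steps. Near the Gaussians we bound $\|f\|_p$ from below by testing against one function in $L^{p'}$, so that only the $L^{p'}$ norm has to be expanded. Far from the Gaussians we multiply $f$ by a randomly centered Gaussian window that shrinks continuously. On average this does not increase the deficit in \eqref{eq:HY}, and a continuous function seen through a narrow Gaussian window is nearly Gaussian. We stop as soon as the first step applies.

Besides \eqref{eq:HY} and textbook material, Theorem \ref{thm:HY} uses only the uniform convexity inequality \cite{BCL}
\begin{equation}\label{eq:UC}
\|F+G\|_p^2+\|F-G\|_p^2\ge2\|F\|_p^2+2(p-1)\|G\|_p^2,\qquad 1<p\le2,
\end{equation}
which holds on any measure space.

\begin{remark}
Ammari \cite{A} and Ammari and Figalli \cite{AF} have recently proved sharp stability theorems for Brascamp--Lieb inequalities without the restriction $p_j<2$, and \cite{AF} characterizes the Gaussian-stable data. Those theorems concern nonnegative inputs and have constants that depend on the datum, so they do not contain Theorem \ref{thm:BL}.
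\end{remark}

\begin{remark}
The passage from local to global stability along a continuous flow is a known device; see Christ \cite{CRS} and Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL}. It is used in \cite{AF} with the heat flow, but the corresponding heat-flow monotonicity fails in general for \eqref{eq:HY} \cite{BBC}. Our random flow is Eldan's stochastic localization \cite{E} of $|f|^p$, written under Wiener measure. Its monotonicity, Lemma \ref{lem:window}, is an analogue of Ball's inequality (see \cite[Lemma 6.1]{BCCT}) and is proved by Beckner's tensorization argument \cite{B}. Closely related monotone quantities have been used to prove sharp Hausdorff--Young inequalities themselves \cite{J,IV,QX}. The contribution here is to stop this flow, and so obtain stability.
\end{remark}

\begin{remark}
In the local step, the Hermite form of the Fourier transform is Beckner's \cite{B}, and the orthogonality conditions and the underlying spectral gap appear in \cite{C}. For a general treatment of duality in stability problems see Carlen \cite{Ca}.
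\end{remark}

\section{Proof of Theorem \ref{thm:BL}}

We deduce Theorem \ref{thm:BL} from Theorem \ref{thm:HY} as in \cite{BC}. The link is the Fourier invariance of Brascamp--Lieb constants \cite{BBBCF}, and we include a proof of the part that we need.

\begin{lemma}\label{lem:dual}
Under the hypotheses of Theorem \ref{thm:BL},
\begin{equation}\label{eq:dual}
\Big|\int_{\R^d}\prod_{j=1}^m f_j(B_jx)\dd x\Big|\le\BL(\bB,\bp)\prod_{j=1}^m\bA_{p_j}^{-d_j}\|\widehat f_j\|_{p_j'}.
\end{equation}
\end{lemma}

\begin{proof}
Let $H\subset\R^{d_1}\times\dots\times\R^{d_m}$ be the range of $B=(B_1,\dots,B_m)$. Since every $p_j>1$, condition \eqref{eq:dim} for lines shows that each $x\ne0$ has $B_jx\ne0$ for at least two indices. Thus $B$ is injective, and $H$ meets each factor $\R^{d_j}$ only at $0$. The second property says that the coordinate projections $\pi_j:H^\perp\to\R^{d_j}$ are surjective, so that $(\boldsymbol\pi,\bp')=((\pi_j),(p_j'))$ is a Brascamp--Lieb datum.

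For a Schwartz function $F$ we have $\int_HF=\int_{H^\perp}\widehat F$, by Fourier inversion on $H^\perp$. Hence there is $\kappa>0$, depending only on $B$, such that
\[
\int_{\R^d}\prod_j f_j\circ B_j=\kappa\int_{H^\perp}\prod_j\widehat f_j\circ\pi_j
\]
for all Schwartz functions $f_j$. The Fourier transform permutes the positive centered Gaussians, and these give equality in \eqref{eq:HY}. Lieb's theorem, applied to both data, therefore gives
$\kappa\BL(\boldsymbol\pi,\bp')=\BL(\bB,\bp)\prod_j\bA_{p_j}^{-d_j}$.
Now \eqref{eq:BL} for $(\boldsymbol\pi,\bp')$ yields \eqref{eq:dual} for Schwartz functions. Both sides of \eqref{eq:dual} are continuous on $\prod_jL^{p_j}$, so it holds in general.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BL}]
Apply Theorem \ref{thm:HY} to each factor on the right of \eqref{eq:dual}.
\end{proof}

\section{Stability near the Gaussians}

From now on we fix $p\in(1,2)$ and write $q=p'$ and $\cF f=\bA_p^{-n}\widehat f$. Constants $C$, and those implicit in the $O$ notation, depend only on $p$. For $0\ne f\in L^p(\R^n)$ define
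\begin{equation}\label{eq:defs}
\delta(f)=1-\frac{\|\cF f\|_q}{\|f\|_p},\qquad
\sigma(f)=1-\sup_{g\in\GG(n)}\frac{\big|\int f\overline g\big|}{\|f\|_p\|g\|_q}.
\end{equation}
Both have the form $1-S(f)/\|f\|_p$ for a seminorm $S\le\|\cdot\|_p$, so they take values in $[0,1]$ and are continuous on $L^p\setminus\{0\}$. Both vanish on $\GG(n)$; for $\sigma$, take $g=|f|^{p-2}f$. The quantities $\delta(f)$, $\sigma(f)$ and $\dist_p(f,\GG(n))/\|f\|_p$ are invariant under the \textit{symmetries}
\[
f(x)\mapsto ce^{i\omega\cdot x}f(Lx+a),\qquad c\ne0,\quad \omega,a\in\R^n,\quad L\in GL_n(\R),
\]
which act transitively on $\GG(n)$.

\begin{proposition}\label{prop:local}
Every nonzero $f\in L^p(\R^n)$ satisfies
\begin{equation}\label{eq:dist}
\Big(\frac{\dist_p(f,\GG(n))}{\|f\|_p}\Big)^2\le\frac4{p-1}\,\sigma(f).
\end{equation}
Moreover, there is $\eta\in(0,1)$, depending only on $p$, such that
\begin{equation}\label{eq:local}
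\delta(f)\ge\frac{2-p}2\,\sigma(f)\quad\text{whenever }\sigma(f)\le\eta.
\end{equation}
\end{proposition}

Let $\gamma$ be the standard Gaussian probability measure on $\R^n$, and $\varphi$ its density. Write $\|\cdot\|_{p,\gamma}$ for the norm of $L^p(\gamma)$, and $\langle u,v\rangle=\Re\int u\overline v\dd\gamma$. For $u\in L^p(\gamma)$ let $u_k$ be the component of $u$ in the span of the Hermite polynomials of degree $k$. This is well defined because polynomials lie in $L^q(\gamma)$, and $(\Re u)_k=\Re u_k$ because Hermite polynomials are real.

\begin{lemma}\label{lem:normal}
After a symmetry, any nonzero $f\in L^p(\R^n)$ has the form $f=(1+u)\varphi^{1/p}$, where
\begin{equation}\label{eq:normal}
u_0=u_1=\Re u_2=0\qquad\text{and}\qquad\sigma(f)=1-\|1+u\|_{p,\gamma}^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
The supremum in \eqref{eq:defs} is positive, since $\widehat{f\varphi}\ne0$. To see that it is attained, fix a positive Gaussian $\psi$ of norm $1$ in $L^q(\R)$. Up to a unimodular constant, each $g\in\GG(n)$ with $\|g\|_q=1$ can be written, in suitable orthonormal coordinates, as
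\[
g(x)=e^{i\omega\cdot x}\prod_{l=1}^n\lambda_l^{1/q}\psi(\lambda_l(x_l-a_l)).
\]
The integral of the $l$th factor over $[-R,R]$ is at most $(2R)^{1/p}$, and tends to $0$ as $(\lambda_l,a_l)$ leaves the compact subsets of $(0,\infty)\times\R$. If that happens for some $l$, then $g\to0$ in $L^1_{\mathrm{loc}}$, and so weakly in $L^q$. Along a maximizing sequence the $(\lambda_l,a_l)$ therefore stay in a compact set, and on a subsequence $|g|$ converges in $L^q$ to a Gaussian. The Riemann--Lebesgue lemma then forces $\omega$ to stay bounded, and a further subsequence converges to a maximizer.

After a symmetry we may assume that $\varphi^{1/q}$ is a maximizer and that $\int f\varphi^{1/q}=1$. Writing $f=(1+u)\varphi^{1/p}$, we obtain the formula for $\sigma(f)$. Let $P=u_0+u_1+\Re u_2$. For small real $s$ we have $e^{sP}\varphi^{1/q}\in\GG(n)$, so that
\[
\langle1+u,e^{sP}\rangle\le\|e^{sP}\|_{q,\gamma},
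\]
with equality at $s=0$. Differentiating there gives $\langle1+u,P\rangle=\langle1,P\rangle$. Thus $\|P\|_{2,\gamma}^2=\langle u,P\rangle=0$.
\end{proof}

We next transfer $\cF$ to Gaussian space. Put $\rho=\sqrt{p-1}<1$, so that $q-1=\rho^{-2}$, and define $T$ by
\[
\cF(F\varphi^{1/p})(\xi)=TF(y)\,\cF(\varphi^{1/p})(\xi),\qquad y=2\pi\sqrt{pq}\,\xi.
\]
The measure $|\cF(\varphi^{1/p})(\xi)|^q\dd\xi$ has mass $1$ and is proportional to $e^{-|y|^2/2}\dd y$, so it equals $\mathrm{d}\gamma(y)$. Hence
\begin{equation}\label{eq:T}
\|\cF(F\varphi^{1/p})\|_q=\|TF\|_{q,\gamma}.
\end{equation}
By \eqref{eq:HY}, $T$ is a contraction from $L^p(\gamma)$ to $L^q(\gamma)$, and then so is its adjoint $T^*$. A Gaussian integration shows that $T$ maps the Hermite generating function $e^{z\cdot x-|z|^2/2}$, $z\in\R^n$, to $e^{-i\rho z\cdot y+\rho^2|z|^2/2}$. Differentiating at $z=0$ and using the density of polynomials in $L^p(\gamma)$, we obtain
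\begin{equation}\label{eq:Hermite}
(TF)_k=(-i\rho)^kF_k,\qquad(T^*F)_k=(i\rho)^kF_k.
\end{equation}

Finally we expand the $L^q$ norm. For $z\in\CC$ let $Jz=\rho^{-2}\Re z+i\Im z$, and for $h\in L^2(\gamma)$ let
\[
\cQ(h)=\langle h,Jh\rangle=\rho^{-2}\|\Re h\|_{2,\gamma}^2+\|\Im h\|_{2,\gamma}^2.
\]
Then $\cQ(h)=\sum_k\cQ(h_k)$. With $r=\min(q,3)>2$ we have
\[
|1+z|^q\le1+q\Re z+\tfrac q2\big(\rho^{-2}(\Re z)^2+(\Im z)^2\big)+C(|z|^r+|z|^q),
\]
by Taylor's theorem if $|z|\le\frac12$, and because every term is $O(|z|^q)$ otherwise. Integrating, and using $(1+s)^{1/q}\le1+s/q$, gives
\begin{equation}\label{eq:Taylor}
\|1+h\|_{q,\gamma}\le1+\tfrac12\cQ(h)+C\big(\|h\|_{q,\gamma}^r+\|h\|_{q,\gamma}^q\big)
\quad\text{if $h\in L^q(\gamma)$ and $h_0=0$.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Take $f$ as in Lemma \ref{lem:normal}, and write $\|f\|_p=\|1+u\|_{p,\gamma}=1+\eps$. Then $\eps\ge0$ and $\sigma(f)=\eps/(1+\eps)$. Apply \eqref{eq:UC} with $F=1+u/2$ and $G=u/2$. Since $\|F\|_{p,\gamma}\ge|F_0|=1$, this gives
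\begin{equation}\label{eq:u}
\|u\|_{p,\gamma}^2\le\frac2{p-1}\big((1+\eps)^2-1\big)\le\frac4{p-1}\,\eps(1+\eps).
\end{equation}
As $\dist_p(f,\GG(n))\le\|u\|_{p,\gamma}$, we obtain \eqref{eq:dist}.

Now suppose that $\eps\le1$, and set
\[
v=Tu,\qquad w=T^*Jv.
\]
By \eqref{eq:u} and contractivity, $\|v\|_{q,\gamma}$ and $\|w\|_{q,\gamma}$ are $O(\eps^{1/2})$, and so $\cQ(v)=O(\eps)$. By \eqref{eq:normal} and \eqref{eq:Hermite}, neither $v$ nor $w$ has a component of degree $0$ or $1$. Also $v_2=-\rho^2u_2$ is purely imaginary, so that $w_2=-\rho^2v_2$. For $k\ge3$ we have $w_k=(i\rho)^kJv_k$, whence
\[
\cQ(w_k)\le\rho^{2k-2}\|Jv_k\|_{2,\gamma}^2\le\rho^{2k-4}\cQ(v_k)\le\rho^2\cQ(v_k).
\]
Summing over $k$ gives $\cQ(w)\le\rho^2\cQ(v)=(p-1)\cQ(v)$.

Since $\langle u,w\rangle=\langle v,Jv\rangle=\cQ(v)$, H\"older's inequality and \eqref{eq:Taylor} give
\[
1+\cQ(v)=\langle1+u,1+w\rangle\le(1+\eps)\Big(1+\frac{p-1}2\cQ(v)+O(\eps^{r/2})\Big).
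\]
Thus $\frac{3-p}2\cQ(v)\le\eps+O(\eps^{r/2})$. By \eqref{eq:T} and a second use of \eqref{eq:Taylor},
\[
\|\cF f\|_q=\|1+v\|_{q,\gamma}\le1+\frac\eps{3-p}+O(\eps^{r/2}).
\]
Consequently
\[
\delta(f)\ge\Big(\frac{2-p}{3-p}-C\eps^{r/2-1}\Big)\sigma(f).
\]
Since $3-p<2$ and $r>2$, this proves \eqref{eq:local} for a sufficiently small $\eta=\eta(p)$.
\end{proof}

\section{Stability far from the Gaussians; proof of Theorem \ref{thm:HY}}

It remains to treat functions with $\sigma(f)>\eta$. The next proposition shows that they inherit the bound that \eqref{eq:local} provides on the level set $\sigma=\eta$.

\begin{proposition}\label{prop:global}
Let $\eta,\theta\in(0,1)$, and suppose that $\delta(h)\ge\theta$ for every nonzero $h\in L^p(\R^n)$ with $\sigma(h)=\eta$. Then $\delta(f)\ge\theta$ for every nonzero $f\in L^p(\R^n)$ with $\sigma(f)>\eta$.
\end{proposition}

We begin with the effect of a single Gaussian window.

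\begin{lemma}\label{lem:window}
If $h\in C_c(\R^n)$, $g\in\GG(n)$ and $\|g\|_p=1$, then
\[
\|\cF h\|_q^p\le\int_{\R^n}\big\|\cF\big(h\,g(a-\cdot)\big)\big\|_q^p\dd a.
\]
\end{lemma}

\begin{proof}
Let $V(a,\xi)=\cF(h\,g(a-\cdot))(\xi)$. For fixed $\xi$ this is a convolution in $a$, and its image under $\cF$ is $\zeta\mapsto\cF h(\xi+\zeta)\,\cF g(\zeta)$. Using in turn $\|\cF g\|_q=1$, inequality \eqref{eq:HY} in the variable $a$, and Minkowski's integral inequality with exponent $q/p>1$, we find that
\begin{align*}
\|\cF h\|_q^q&=\iint|\cF h(\xi+\zeta)\,\cF g(\zeta)|^q\dd\zeta\dd\xi\\
&\le\int\|V(\cdot,\xi)\|_p^q\dd\xi
\le\Big(\int\|V(a,\cdot)\|_q^p\dd a\Big)^{q/p}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:global}]
Since $\delta$ and $\sigma$ are continuous, we may assume that $f\in C_c(\R^n)$ and $\|f\|_p=1$. Let $(W_t)_{t\ge0}$ be a standard Brownian motion in $\R^n$, and set
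\[
e_{t,y}(x)=\exp\Big(\frac{x\cdot y-t|x|^2/2}p\Big),\qquad f_t=f\,e_{t,W_t}.
\]
Then $t\mapsto f_t$ is a continuous path in $L^p\setminus\{0\}$ that starts at $f$. For $t>0$ the density $\varphi_t(y)=(2\pi t)^{-n/2}e^{-|y|^2/(2t)}$ of $W_t$ satisfies
\begin{equation}\label{eq:shift}
e_{t,y}(x)^p\,\varphi_t(y)=\varphi_t(y-tx).
\end{equation}
It follows that for every $h\in C_c(\R^n)$,
\begin{equation}\label{eq:step}
\EE\|h\,e_{t,W_t}\|_p^p=\|h\|_p^p,\qquad
\EE\|\cF(h\,e_{t,W_t})\|_q^p\ge\|\cF h\|_q^p.
\end{equation}
Indeed, the first relation follows by integrating \eqref{eq:shift} in $y$. After \eqref{eq:shift} and the substitution $y=ta$, the second is Lemma \ref{lem:window} with $g(x)=(t^n\varphi_t(tx))^{1/p}$.

Now $f_{s+t}=f_s\,e_{t,W_{s+t}-W_s}$, and the increment $W_{s+t}-W_s$ has density $\varphi_t$ and is independent of the path up to time $s$. So \eqref{eq:step} with $h=f_s$ shows that
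\[
M_t=\|f_t\|_p^p\quad\text{is a martingale},\qquad
N_t=\|\cF f_t\|_q^p\quad\text{is a submartingale}.
\]
Both have continuous paths, and $0\le N_t=(1-\delta(f_t))^pM_t\le M_t$.

Consider the stopping time $\tau=\inf\{t\ge0:\sigma(f_t)\le\eta\}$. If $\tau$ is finite then $\sigma(f_\tau)=\eta$ by continuity, and so $N_\tau\le(1-\theta)^pM_\tau$ by hypothesis. The optional stopping theorem, at the bounded time $\tau\wedge t=\min(\tau,t)$, gives
\begin{equation}\label{eq:stop}
\begin{aligned}
(1-\delta(f))^p=N_0\le\EE N_{\tau\wedge t}
&\le(1-\theta)^p\,\EE M_{\tau\wedge t}+\EE\big[M_t\one_{\{\tau>t\}}\big]\\
&\le(1-\theta)^p+\EE\big[M_t\one_{\{\sigma(f_t)>\eta\}}\big].
\end{aligned}
\end{equation}

It suffices to show that the last expectation tends to $0$ as $t\to\infty$. By \eqref{eq:shift} and the substitution $y=tx+\sqrt t\,z$, it equals
\begin{equation}\label{eq:tail}
\iint|f(x)|^p\,\one\big\{\sigma\big(f\,e_{t,\,tx+\sqrt tz}\big)>\eta\big\}\dd\gamma(z)\dd x.
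\end{equation}
Fix $z$, and fix $x$ with $f(x)\ne0$. Composition with the affine map $b\mapsto x+b/\sqrt t$ turns $f\,e_{t,\,tx+\sqrt tz}$ into a constant multiple of
\[
b\mapsto f(x+b/\sqrt t)\,e^{-|b-z|^2/(2p)}.
\]
As $t\to\infty$ this converges in $L^p$ to the Gaussian $f(x)e^{-|b-z|^2/(2p)}$, because $f$ is bounded and continuous. By the invariance and continuity of $\sigma$, the indicator in \eqref{eq:tail} vanishes for all large $t$. Dominated convergence shows that \eqref{eq:tail} tends to $0$, and \eqref{eq:stop} gives $\delta(f)\ge\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HY}]
Take $\eta=\eta(p)$ from Proposition \ref{prop:local}. By \eqref{eq:local}, Proposition \ref{prop:global} applies with $\theta=\frac{2-p}2\eta$. The two propositions together show that every nonzero $f\in L^p(\R^n)$ satisfies
\[
\delta(f)\ge\frac{2-p}2\min(\sigma(f),\eta)\ge\frac{2-p}2\,\eta\,\sigma(f).
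\]
By \eqref{eq:dist}, the theorem holds with $c(p)=\frac18(p-1)(2-p)\eta$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} B. Ammari, \textit{Sharp quantitative stability of extremizable Brascamp--Lieb inequalities}, arXiv:2611.39551.

\bibitem{AF} B. Ammari and A. Figalli, \textit{Quantitative stability without optimizers: sharp Gaussian approximation for Brascamp--Lieb inequalities}, arXiv:2612.02326.

\bibitem{BCL} K. Ball, E. A. Carlen and E. H. Lieb, \textit{Sharp uniform convexity and smoothness inequalities for trace norms}, Invent. Math. \textbf{115} (1994), 463--482.

\bibitem{B} W. Beckner, \textit{Inequalities in Fourier analysis}, Ann. of Math. \textbf{102} (1975), 159--182.

\bibitem{BBBCF} J. Bennett, N. Bez, S. Buschenhenke, M. G. Cowling and T. C. Flock, \textit{On the nonlinear Brascamp--Lieb inequality}, Duke Math. J. \textbf{169} (2020), 3291--3338.

\bibitem{BBC} J. Bennett, N. Bez and A. Carbery, \textit{Heat-flow monotonicity related to the Hausdorff--Young inequality}, arXiv:0806.4329.

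\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, \textit{The Brascamp--Lieb inequalities: finiteness, structure and extremals}, Geom. Funct. Anal. \textbf{17} (2008), 1343--1415.

\bibitem{BC} J. Bennett and M. Christ, \textit{Remarks on Gaussian-stability for Brascamp--Lieb inequalities}, arXiv:2601.05551.

\bibitem{Ca} E. A. Carlen, \textit{Duality and stability for functional inequalities}, arXiv:1609.00936.

\bibitem{C} M. Christ, \textit{A sharpened Hausdorff--Young inequality}, arXiv:1406.1210.

\bibitem{CRS} M. Christ, \textit{A sharpened Riesz--Sobolev inequality}, arXiv:1706.02007.

\bibitem{DEFFL} J. Dolbeault, M. J. Esteban, A. Figalli, R. L. Frank and M. Loss, \textit{Sharp stability for Sobolev and log-Sobolev inequalities, with optimal dimensional dependence}, arXiv:2209.08651.

\bibitem{E} R. Eldan, \textit{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. \textbf{23} (2013), 532--569.

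\bibitem{IV} P. Ivanisvili and A. Volberg, \textit{From discrete flow of Beckner to continuous flow of Janson in complex hypercontractivity}, arXiv:1709.08095.

\bibitem{J} S. Janson, \textit{On complex hypercontractivity}, J. Funct. Anal. \textbf{151} (1997), 270--280.

\bibitem{L} E. H. Lieb, \textit{Gaussian kernels have only Gaussian maximizers}, Invent. Math. \textbf{102} (1990), 179--208.

\bibitem{QX} H. Qiu and X. Xiong, \textit{Noncommutative sharp Hausdorff--Young inequality}, arXiv:2609.10424.

\end{thebibliography}

\end{document}
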